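\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{LM}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{conj}{Conjecture}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\C}{\mathbb C}

\title{\textbf{Distinction of induced representations\\ and the Plancherel formula for Galois pairs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E/F$ be a quadratic extension of $p$-adic fields and $\mathbf H$ any connected reductive group over $F$. We prove an explicit Plancherel formula for $\mathbf H(F)\backslash \mathbf H(E)$, and we classify the discrete series of this space in terms of the distinguished square-integrable representations of Levi subgroups. The formula is established for every quotient $H\backslash G$ of connected reductive $p$-adic groups, symmetric or not, which satisfies the temperedness inequality of Benoist and Kobayashi.
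\end{abstract}

\section*{Introduction}

Let $E/F$ be a quadratic extension of $p$-adic fields, $\mathbf H$ a connected reductive group over $F$, and put $H=\mathbf H(F)$, $G=\mathbf H(E)$. A smooth representation $\pi$ of $G$ is called distinguished when it carries a nonzero $H$-invariant linear form $\ell$. We call $\ell$ square-integrable when all the functions $g\mapsto \ell(\pi(g)u)$ lie in $L^2(H\backslash G)$. Our purpose is to decompose $L^2(H\backslash G)$ explicitly for every $\mathbf H$, and in particular to find all the square-integrable forms.

For $\mathbf H=GL(2n)$, Matringe \cite{M1} proved that $\Delta^\sigma\times\Delta^\vee$ is distinguished, where $\Delta$ is quasi-square-integrable and $\sigma$ is the Galois involution. His starting point is an integral over the open orbit of $H$ in a flag variety, and his result led to the classification of distinguished generic representations \cite{M2}. For general groups, invariant forms on induced representations are constructed in \cite{BD} and \cite{MO}.

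It is another matter to know which of these forms occur in $L^2(H\backslash G)$, and with which density. The Plancherel theorems of Delorme \cite{D2} and of Sakellaridis and Venkatesh \cite{SV} reduce this to the discrete series of $H\backslash G$ and of smaller spaces, which they leave undetermined. Complete answers were obtained by Beuzart-Plessis when $\mathbf H$ is a general linear or a unitary group \cite{BP2,BP3}, with tools special to $GL(n)$, and by Harinck \cite{Ha} for $\C/\mathbb R$. Outside Galois pairs, they are known for linear periods \cite{Du}, and when tempered coefficients are integrable over $H$ (\cite{SV}, Section 6.2). Discrete series induced from Galois stable Levi subgroups of $GL(n)$ were constructed in \cite{Sm} and \cite{KT}. For the discrete series of an arbitrary Galois pair we obtain the following.

\begin{thmA}
Let $P$ be a parabolic subgroup of $G$ with Levi subgroup $L$, let $A_L$ be the maximal $F$-split central torus of $L$, and let $\tau$ be an irreducible square-integrable representation of $L$. Denote by $\mu(\tau)$ the value at $\tau$ of Harish-Chandra's $\mu$-function for $G$.
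\begin{enumerate}
\item If $\mu(\tau)=0$, or if no conjugate of $A_L$ lies in $H$, then the induced representation $I_P(\tau)$ has no nonzero square-integrable invariant form.
\item If $A_L\subset H$ and $\mu(\tau)\neq0$, the square-integrable invariant forms on $I_P(\tau)$ are exactly the forms
$$u\mapsto\int_{(P\cap H)\backslash H}\ell(u(h))\,dh,\qquad \ell\in \Hom_{L\cap H}(\tau,\C).$$
\end{enumerate}
\end{thmA}

As $L^2(H\backslash G)$ is tempered, this accounts for all of its discrete series. When $\mathbf H$ is split, every $A_L$ has a conjugate in $H$. The spaces $\Hom_{L\cap H}(\tau,\C)$ are those whose dimension is given by the character formula of \cite{BP1}.

Theorem A is the atomic part of our main result, Theorem \ref{main}, which is a formula
$$\int_H f(h)\,dh=\sum_{(L,\tau)}\ \sum_{S\subset A_L}\ \int_{\cO^S}\cP_{S,\chi}\big(I_P(\tau\chi)(\check f)\big)\,d_S\chi ,\qquad f\in C_c^\infty(G).$$
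Here $S$ runs through finitely many subtori of $A_L$, and $\cO^S$ is the set of unitary unramified $\chi$ such that $\tau\chi$ is trivial on $S$. The positive form $\cP_{S,\chi}$ is made of a regularized integral of coefficients on the centralizer of $S$, an inverse intertwining operator, and integrals over closed orbits. The theorem holds for all pairs of connected reductive groups $H\subset G$ satisfying the inequality of \cite{BK}. Besides Galois pairs, this includes $GL(n)\times GL(n)\subset GL(2n)$, $GL(n)\times GL(n+1)\subset GL(2n+1)$, $GL(n,E)\subset GL(2n,F)$, and many non spherical pairs.

The proof rests on one observation. The period of a wave packet is a measure in the spectral parameter, so by Wiener's lemma its mass on a subtorus can be read from its Fourier coefficients at infinity. Such a coefficient is the period of a wave packet which has travelled far away in $G$, and there it can be computed on a Levi subgroup. Moving wave packets to infinity is an idea from the scattering theory of Bernstein and of \cite{SV}. The shape of the formula is suggested by the global formula of Lapid and Rogawski \cite{LR} for periods of pseudo-Eisenstein series.

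After fixing notations in the first section, we estimate translated wave packets in the second, and we regularize periods of tempered coefficients in the third. The fourth section contains the Plancherel formula, and the fifth the classification of discrete series. In the sixth we return to Galois pairs, prove Theorem A, and express the continuous densities through open orbit integrals such as the one in \cite{M1}. Two standard lemmas are proved in the appendix.

To close, we recall what is expected on the dual side, in terms of the quasi-split group $\mathbf H^{op}$ and the quadratic character $\omega$ of $H$ defined in \cite{P}.

\begin{conj}[Prasad \cite{P}, Sakellaridis and Venkatesh \cite{SV}]
Let $\mathbf H$ be quasi-split. The spectrum of $L^2(H\backslash G,\omega)$ lies in base changes of tempered $L$-packets of $\mathbf H^{op}(F)$, and its discrete part comes from discrete parameters.
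\end{conj}

We do not prove this conjecture, and we do not express our densities as values of $L$-functions. Our results describe the whole spectrum in terms of the distinction of square-integrable representations and of the $\mu$-function, and they use no Langlands correspondence.

\section{Notations}

From now on $F$ is a $p$-adic field with uniformizer $\varpi$ and residual cardinality $q$, and $H\subset G$ are the groups of $F$-points of any two connected reductive groups over $F$. Tori, parabolic subgroups and cocharacters are defined over $F$. The letters $C$ and $\epsilon$ stand for positive constants which may change from line to line.

For a cocharacter $Y$ of $G$ we put $y=Y(\varpi)$. We denote by $Q_Y=MN$ the parabolic subgroup such that $M$ is the centralizer of $Y$ and $N$ is contracted by $y$, and by $\rho_G(Y)$ half the sum of the positive weights of $Y$ on the Lie algebra of $G$. We say that the pair $(G,H)$ is \emph{tempered} if
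\begin{equation}\label{temp}
2\rho_H(Y)\leq\rho_G(Y)\quad\text{for all cocharacters $Y$ of $H$.}
\end{equation}

We fix maximal split tori $A^H_0\subset A_0$ of $H$ and $G$. We denote by $W$ the Weyl group of $A_0$, by $M_0$ its centralizer, and by $\fa$ the space $X_*(A_0)\otimes\mathbb R$, with a $W$-invariant Euclidean structure. The homomorphism $\nu:M_0\to\fa$ is normalized by $\nu(y)=Y$. For a Levi subgroup $M\supset M_0$, we denote by $A_M$ its split center, by $\fa_M\subset\fa$ the corresponding subspace, and by $W^M$ its Weyl group. We write $Z=Z_G+Z^G$ for the orthogonal decomposition of $Z\in\fa$ with $Z_G\in\fa_G$.

We fix a closed chamber $\fa^+$, put $M_0^+=\nu^{-1}(\fa^+)$, and denote by $Z^+$ the point of $WZ\cap\fa^+$. One has $|Z_1^+-Z_2^+|=\min_w|Z_1-wZ_2|$. The function $\rho_G$ extends to $\fa$, and is linear on each closed chamber. We fix a special maximal compact subgroup $K$ in good position, and put $[g]=\nu(m)$ if $g\in KmK$ with $m\in M_0^+$.

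The same objects for $H$ are written $\fa^H\subset\fa$, $\fa^{H,+}$, $M_0^{H,+}$, $K_H$, and again $\nu$. For $m\in M_0^{H,+}$ and $h\in K_HmK_H$ one has
\begin{equation}\label{cartan}
\vol(K_HmK_H)\leq Cq^{2\rho_H(\nu(m))},\qquad |[h]-\nu(m)^+|\leq C .
\end{equation}

Haar measures on reductive groups are fixed arbitrarily. For a parabolic subgroup $Q=MN$ with opposite $\bar Q=M\bar N$, let $\delta_Q(m)$ be the modulus of $m$ acting on $N$. We choose measures on $N$ and $\bar N$ such that $dg=\delta_Q(m)\,d\bar n\,dm\,dn$ on $\bar NMN$. Integration over $Q\backslash G$ means integration over $\bar N$. It defines the duality between the normalized induced representations $I_Q(\sigma)$ and $I_Q(\sigma^\vee)$. The standard intertwining operator is $J_{\bar Q|Q}u(g)=\int_{\bar N}u(\bar ng)\,d\bar n$. The same conventions apply to $H$ and to its conjugates $H_x=xHx^{-1}$, which carry the measure of $H$. The following lemma is proved in the appendix.

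\begin{LM}\label{volume}
Let $Q=MN$ be a standard parabolic subgroup of $H$ and $K_M=K_H\cap M$. Let $c$ and $\bar c$ be the constants such that integration over $Q\backslash H$ and over $\bar Q\backslash H$ are $c$ and $\bar c$ times the mean value over $K_H$. If $m\in M_0^{H,+}$ and $\alpha(\nu(m))$ is large enough for all roots $\alpha$ of $N$, then
$$\vol(K_HmK_H)=c\bar c\,\delta_Q(m)^{-1}\vol(K_MmK_M).$$
\end{LM}

\section{Translation of wave packets}

Let $L\supset M_0$ be a Levi subgroup of $G$, and $\tau$ an irreducible unitary square-integrable representation of $L$. We denote by $\cO$ the compact torus of unitary unramified characters of $L$, with a Haar measure $d\chi$. A \emph{regular function} on $\cO$ is a linear combination of its characters. For any unramified $\chi$, we denote by $\omega_\chi$ the character by which $A_L$ acts on $\tau\chi$, and we define $\mathrm{Re}\,\chi\in\fa_L$ by $|\omega_\chi(y)|=e^{\langle \mathrm{Re}\,\chi,Y\rangle}$.

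Put $\pi_\chi=I_P(\tau\chi)$, for $P$ with Levi subgroup $L$, realized on a fixed space of functions on $K$. An \emph{amplitude} is a map $\chi\mapsto\psi(\chi)\in\pi_\chi\otimes\pi_\chi^\vee$ which takes its values in a finite dimensional space and is holomorphic near $\cO$. We put $\Phi(u\otimes v,g)=\langle\pi_\chi(g)u,v\rangle$, and we also see $u\otimes v$ as an operator of rank one. Let $\mu^G(\chi)$ be the inverse of the scalar $J_{P|\bar P}J_{\bar P|P}$. The wave packet of $\psi$ is
$$f_\psi(g)=\int_\cO\Phi(\psi(\chi),g)\,\mu^G(\chi)\,d\chi .$$
We recall four facts from the theory of Harish-Chandra and Casselman (\cite{W}, Chapters III to VIII, and \cite{C}, Sections 4 and 6).

\medskip
\noindent\textbf{(W1)} The function $\mu^G$ is rational, nonzero, holomorphic near $\cO$, nonnegative on $\cO$, and invariant under unramified characters of $G$. Conjugation by intertwining operators identifies the amplitudes for the various $P$, without changing $\Phi$. If $Q=MN$ with $M\supset L$, we can thus take $\pi_\chi=I_Q(\sigma_\chi)$, where $\sigma_\chi$ is induced from $\tau\chi$ to $M$. The function $\mu^G/\mu^M$ and the operator
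$$\mathcal J=J_{Q|\bar Q}^{-1}=(\mu^G/\mu^M)\,J_{\bar Q|Q}:\ I_Q(\sigma_\chi^\vee)\to I_{\bar Q}(\sigma_\chi^\vee)$$
are holomorphic near $\cO$. At a point of $\cO$, the operator $\mathcal J$ is zero if $\mu^G/\mu^M$ vanishes there, and bijective otherwise.

\medskip
In this situation we define an amplitude $\psi[g_1,g_2]$ for the group $M$, by extending linearly the rule
$$(u\otimes v)[g_1,g_2]=u(g_1)\otimes(\mathcal Jv)(g_2)\in\sigma_\chi\otimes\sigma_\chi^\vee .$$

\noindent\textbf{(W2)} Let $Q=MN$ be any parabolic subgroup with $M\supset M_0$, and let $\Phi_Q$ be the weak constant term of $\Phi$ along $Q$. For $\chi\in\cO$ and $m\in M$,
$$\mu^G(\chi)\,\Phi_Q(\psi(\chi),m)=\sum_w\mu^M(w\chi)\,\Phi^M\big((w\psi)[1,1](w\chi),m\big).$$
The sum is over the $w\in W^M\backslash W/W^L$ such that $wLw^{-1}\subset M$, and $w\psi$ is $\psi$ transported to the pair $(wLw^{-1},w\tau)$.

\medskip
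\noindent\textbf{(W3)} The function $f_\psi$ belongs to the Harish-Chandra Schwartz space. Put $\check f(g)=f(g^{-1})$. Up to a positive constant, $\pi_\chi(\check f_\psi)$ is the sum, over the finitely many pairs $(w,\chi')$ with $w\in N_G(L)/L$ and $w(\tau\chi')\simeq\tau\chi$, of the operators $\psi(\chi')$ transported by unitary isomorphisms $\pi_{\chi'}\simeq\pi_\chi$. On the irreducible tempered representations which occur in no $\pi_\chi$, the function $\check f_\psi$ acts by zero. For suitably normalized $d\chi$, every $f\in C_c^\infty(G)$ is the finite sum of the wave packets of the amplitudes $\pi_\chi(\check f)$, taken over the pairs $(L,\tau)$ up to conjugacy and unitary unramified twist.

\medskip
\noindent\textbf{(W4)} There are arbitrarily small compact open subgroups $K'$ with the following properties. For $m\in M_0$, let $T_m(\chi)$ be $q^{\rho_G(\nu(m))}\pi_\chi(m)$ followed by the projection on $K'$-fixed vectors, seen as an operator on these vectors. Then $T_mT_{m'}=T_{mm'}$ if $\nu(m)$ and $\nu(m')$ lie in one closed chamber. For $Z\in X_*(A_0)$ and $\chi\in\cO$, the moduli of the eigenvalues of $T_{Z(\varpi)}(\chi)$ lie in a finite subset of $[0,1]$ independent of $\chi$. The eigenvalues of modulus one have the form $\omega_\chi((wZ)(\varpi))$, with $w\in W$ and $wZ\in X_*(A_L)$.

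\medskip
The next lemma is a holomorphic version of the estimates of \cite{W}, VI.2. Its proof is in the appendix.

\begin{LM}\label{error}
Let $Q=MN$ be a proper standard parabolic subgroup and $c>0$. For $m\in M_0^+$, the function $R(\chi,m)=\Phi(\psi(\chi),m)-\delta_Q(m)^{1/2}\Phi_Q(\psi(\chi),m)$ extends holomorphically to a neighbourhood of $\cO$ independent of $m$. On this neighbourhood, with $Z=\nu(m)$,
$$|R(\chi,m)|\leq Cq^{-\rho_G(Z)}e^{-\epsilon|Z^G|+\langle\mathrm{Re}\,\chi,Z_G\rangle}$$
whenever $\alpha(Z)\geq c|Z^G|$ for all roots $\alpha$ of $N$.
\end{LM}

For $Y\in X_*(A_L)$ we put $\psi^Y(\chi)=\omega_\chi(y)^{-1}\psi(\chi)$. The wave packet of $\psi^Y$ stays near the double coset $KyK$, in the following sense.

\begin{prop}\label{bound}
For each amplitude $\psi$ there are $C$ and $\epsilon$ such that, for all $Y\in X_*(A_L)$ and $g\in G$,
$$|f_{\psi^Y}(g)|\leq Cq^{-\rho_G([g])}e^{-\epsilon|[g]-Y^+|}.$$
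\end{prop}

\begin{proof}
We use induction on the semisimple split rank. Since $\psi$ has finitely many translates under $K\times K$, we may take $g=m\in M_0^+$. Put $Z=\nu(m)$. If $Z^G\neq0$, some maximal standard $Q=MN$ satisfies the condition of Lemma \ref{error}, for a $c$ depending only on $G$. By (W2),
\begin{equation}\label{split}
f_{\psi^Y}(m)=\int_\cO\omega_\chi(y)^{-1}R(\chi,m)\mu^G(\chi)\,d\chi+\delta_Q(m)^{1/2}\sum_wf^M_{((w\psi)[1,1])^{wY}}(m).
\end{equation}
If $Z^G=0$, then $m$ is bounded modulo $A_G$, so $\Phi$ itself satisfies the estimate of Lemma \ref{error}. In this case we take $R=\Phi$, and there is no second term.

In the integral we move the contour to $\mathrm{Re}\,\chi=\eta(Y-Z_G)/|Y-Z_G|$, for a small fixed $\eta>0$ (we do not move it if $Y=Z_G$). This bounds it by $Cq^{-\rho_G(Z)}e^{-\epsilon|Z^G|-\eta|Y-Z_G|}$. That is enough, because $|Z-Y^+|\leq|Z^G|+|Y-Z_G|$.

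By induction, each term of the sum is at most $Cq^{-\rho_M(Z)}e^{-\epsilon|Z-w'Y|}$ for some $w'\in W$. We conclude since $\delta_Q(m)^{1/2}q^{-\rho_M(Z)}=q^{-\rho_G(Z)}$ and $|Z-w'Y|\geq|Z-Y^+|$.
\end{proof}

\begin{prop}\label{limit}
Let $Y\in X_*(A_L)$ and $Q_Y=Q=MN$. For $g_1,g_2\in G$ and $m\in M$,
$$\lim_{n\to+\infty}\delta_Q(y^nm)^{-1/2}f_{\psi^{nY}}(g_2^{-1}y^nm\,g_1)=f^M_{\psi[g_1,g_2]}(m).$$
\end{prop}

\begin{proof}
This is clear if $Q=G$. Otherwise, choose the chamber so that $Y$ is dominant. By translating $\psi$ and using the Cartan decomposition of $M$, we may assume that $g_1=g_2=1$ and that $m\in M_0$ is dominant for $M$. For large $n$, Lemma \ref{error} applies to $y^nm$, and the error term contributes $O(e^{-\epsilon n})$.

By (W2), what remains is a sum over $w$ of integrals over $\cO$ of a fixed continuous function times $\omega_\chi(w^{-1}yw)^n\,\omega_\chi(y)^{-n}$. If $w\notin W^M$ then $w^{-1}Y\neq Y$, and the integral tends to zero by the Riemann--Lebesgue lemma. The term $w=1$ is the asserted limit.
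\end{proof}

\section{Regularized periods of tempered coefficients}

We call \emph{coset} a translate of a closed connected subgroup of $\cO$. A subset of a finite union of cosets of dimension $d$ is \emph{thin} if it is contained in a finite union of cosets of smaller dimension.

Let $S$ be a subtorus of $A_L$. The set $\cO^S=\{\chi\in\cO:\ \omega_\chi|_S=1\}$ is a finite, possibly empty, union of cosets of codimension $\dim S$. By Fourier inversion it carries a translation invariant measure $d_S\chi$ such that, for $\varphi$ holomorphic near $\cO$,
\begin{equation}\label{poisson}
\int_S\int_\cO\varphi(\chi)\omega_\chi(z)\,d\chi\,dz=\int_{\cO^S}\varphi(\chi)\,d_S\chi .
\end{equation}
An \emph{$S$-multiplier} is a finite product of functions $1-\omega_\chi(Z(\varpi))$, with $Z\in X_*(A_L)$ and $Z\notin X_*(S)$. Its zeros form a thin subset of any coset of codimension $\dim S$ on which $\omega_\chi|_S$ is constant.

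We will have to apply the results of this section to Levi subgroups, where a character appears. So let $\xi$ be a positive character of $H$ such that
\begin{equation}\label{twist}
\xi(Z(\varpi))\,q^{2\rho_H(Z)-\rho_G(Z)}\leq1\quad\text{for all }Z\in X_*(A_0^H).
\end{equation}
Until the end of the section, $S$ is the identity component of $A_G\cap H$. Applying (\ref{twist}) to $\pm Z$ shows that $\xi$ is trivial on $S$. By (\ref{cartan}) and Proposition \ref{bound}, the function $f_\psi\,\xi$ is integrable on $H$. For $h\in K_HmK_H$ with $m\in M_0^{H,+}$, we put $\|h\|=q^{\rho_G(\nu(m))}$.

\begin{prop}\label{abel}
For $\chi$ outside a thin subset of $\cO^S$, the limit
$$b_\chi(u\otimes v)=\lim_{s\to0^+}\int_{H/S}\langle\pi_\chi(h)u,v\rangle\,\xi(h)\,\|h\|^{-s}\,dh$$
exists for all $u$ and $v$. It is multiplied by $\xi(h_1)^{-1}\xi(h_2)$ when $u$ and $v$ are translated by $h_1,h_2\in H$. For each amplitude $\psi$ there is an $S$-multiplier $p$ such that $p(\chi)b_\chi(\psi(\chi))$ is bounded and, for all regular $\varphi$,
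\begin{equation}\label{abelint}
\int_Hf_{p\varphi\psi}(h)\,\xi(h)\,dh=\int_{\cO^S}p(\chi)\varphi(\chi)\,b_\chi(\psi(\chi))\,\mu^G(\chi)\,d_S\chi .
\end{equation}
If $L=G$, the integral defining $b_\chi$ converges absolutely at $s=0$ for all $\chi\in\cO^S$.
\end{prop}

\begin{proof}
Step 1. Cut $\fa^{H,+}$, modulo $X_*(S)\otimes\mathbb R$, into relatively open rational simplicial cones, each contained in a closed chamber of $G$. The double cosets of $K_H$ in $H/S$ then fall into finitely many disjoint families
$$m=m_0a_1^{n_1}\cdots a_k^{n_k},\qquad n_i\geq0 .$$
Here $a_i=Z_i(\varpi)$, the cocharacters $Z_i\in\fa^{H,+}$ are not central in $G$, and $\nu(m_0),Z_1,\dots,Z_k$ lie in one closed chamber of $G$. We split off the small values of the $n_i$ into families with smaller $k$. By Lemma \ref{volume}, we may then assume that increasing $n_i$ by one multiplies the volume of the double coset by $q^{2\rho_H(Z_i)}$.

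Average $u$ and $v$ over $K_H$, and take $K'$ in (W4) fixing $\pi_\chi(m_0)u$ and $v$. For $s>0$, the contribution of one family to the integral is a constant times
$$\|m_0\|^{-s}\Big\langle\prod_i\big(1-r_i\|a_i\|^{-s}T_{a_i}(\chi)\big)^{-1}\pi_\chi(m_0)u,\ v\Big\rangle,\qquad r_i=\xi(a_i)q^{2\rho_H(Z_i)-\rho_G(Z_i)}\leq1 .$$
The series converge absolutely and uniformly on $\cO^S$, as $\|a_i\|>1$.

Step 2. Let $p_0$ be the product of the functions $1-\omega_\chi((wZ_i)(\varpi))$, over all the $Z_i$ and all $w\in W$ with $wZ_i\in X_*(A_L)$. As no $wZ_i$ is central, $p_0$ is an $S$-multiplier. By (W4), the limit $b_\chi$ exists and is continuous in $\chi$ where $p_0\neq0$. If $L=G$, the operators $T_{a_i}$ have no eigenvalue of modulus one, which gives the last assertion.

For $|t|=1$ and $0\leq r\leq1$ one has $|1-t|\leq2|1-rt|$. Hence, by Cramer's rule, there is a power $p$ of $p_0$ such that
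$$p(\chi)\int_{H/S}\Phi(\psi(\chi),h)\,\xi(h)\,\|h\|^{-s}\,dh$$
is bounded for $\chi\in\cO^S$ and $0<s\leq1$. Insert $\|h\|^{-s}$ in the left side of (\ref{abelint}), integrate over $S$ using (\ref{poisson}), and exchange the two remaining integrals. Dominated convergence on both sides gives (\ref{abelint}).

Finally, the left side of (\ref{abelint}) has the asserted equivariance, and $\varphi$ is arbitrary. Moreover $\mu^G$ does not vanish identically on any component of $\cO^S$, because it is invariant under unramified characters of $G$. The equivariance of $b_\chi$ follows by continuity.
\end{proof}

\section{The Plancherel formula}

In this section and the next, $(G,H)$ is a tempered pair. We denote by $R$ the right regular representation on $L^2(H\backslash G)$.

\begin{LM}\label{measure}
The representation $R$ is tempered. For each amplitude $\psi$, there is a complex measure $D_\psi$ on $\cO$ such that $\int_Hf_{\varphi\psi}=\int_\cO\varphi\,dD_\psi$ for all regular $\varphi$. It is positive if $\psi$ is the constant amplitude $u\otimes\bar u$, where $\bar u\in\pi_\chi^\vee$ is defined by the unitary structure.
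\end{LM}

\begin{proof}
Let $K'$ be an open subgroup of $K$, and $e$ the characteristic function of $H\backslash HK'$. For $f$ compactly supported and bi-invariant under $K'$, one has
\begin{equation}\label{coef}
\langle R(\check f)e,e\rangle=c_{K'}\int_Hf(h)\,dh,\qquad c_{K'}>0 .
\end{equation}
So the coefficient $\kappa(g)=\langle R(g)e,e\rangle$ is proportional to $\vol(H\cap K'gK')/\vol(K'gK')$. By (\ref{temp}) and (\ref{cartan}) this is at most $Cq^{-\rho_G([g])}$. Thus the $L^2$-norm of $\kappa$ on the ball $|[g]|\leq n$ grows polynomially in $n$.

We now argue as in \cite{CHH}. If $f$ is self-adjoint, with norm $\|f\|_r$ in the reduced $C^*$-algebra, the Cauchy--Schwarz inequality gives
$$\langle R(f)^{2n}e,e\rangle\leq Cn^d\,\|f\|_r^{2n-1}\|f\|_2$$
for some $d$. Hence $|\langle R(f)e,e\rangle|\leq\|f\|_r\|e\|^2$, and $e$ generates a tempered representation. Letting $K'$ vary, we see that $R$ is tempered.

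By continuity, (\ref{coef}) holds for wave packets. By (W3), $\|\check f_{\varphi\psi}\|_r\leq C\sup|\varphi|$, and $\check f_{\varphi\psi}$ is a positive element of the reduced $C^*$-algebra if $\varphi\geq0$ and $\psi=u\otimes\bar u$. The lemma follows.
\end{proof}

Let $Y\in X_*(A_L)$ and $Q=Q_Y=MN$. Consider the double cosets $MxH$ such that $Y$ takes its values in $H_x$. Through $x\mapsto x^{-1}Yx$, they correspond to the $H$-conjugacy classes of cocharacters of $H$ which are $G$-conjugate to $Y$. They are therefore in bijection with $WY\cap\fa^{H,+}$, and we represent them by elements of the normalizer of $A_0$.

For such an $x$, the groups $Q_x=Q\cap H_x$ and $\bar Q_x=\bar Q\cap H_x$ are opposite parabolic subgroups of $H_x$, with Levi subgroup $M_x=M\cap H_x$. We denote by $S_x$ the identity component of $A_M\cap H_x$, and we define a character of $M_x$ by
$$\xi_x=\delta_Q^{1/2}\,\delta_{Q_x}^{-1}.$$
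For a cocharacter $Z$ of $M_x$ and large $n$, the inequality (\ref{temp}) for $nY+Z$ reads
$$\xi_x(y)^n\,\xi_x(Z(\varpi))\,q^{2\rho_{M_x}(Z)-\rho_M(Z)}\leq1 .$$
Hence $\xi_x(y)\leq1$. We say that $x$ is \emph{critical} for $Y$ when $\xi_x(y)=1$. In this case the triple $(M,M_x,\xi_x)$ satisfies (\ref{twist}), so $\xi_x$ is trivial on $S_x$, and we can put
$$D_x(\psi)=\int_{Q_x\backslash H_x}\int_{\bar Q_x\backslash H_x}\int_{M_x}f^M_{\psi[h_1x,h_2x]}(m)\,\xi_x(m)\,dm\,dh_2\,dh_1 .$$
The inner integral converges absolutely. It transforms by $\delta_{Q_x}$ in $h_1$ and by $\delta_{\bar Q_x}$ in $h_2$, so the outer integrals make sense, and they are finite sums.

\begin{prop}\label{infinity}
One has $\displaystyle\lim_{n\to+\infty}\int_Hf_{\psi^{nY}}(h)\,dh=\sum_xD_x(\psi)$, where $x$ runs through the double cosets critical for $Y$.
\end{prop}

\begin{proof}
We cut $H$ into the double cosets $K_HmK_H$, which are indexed by the points $\nu(m)$ of a lattice lying in $\fa^{H,+}$. By (\ref{temp}), (\ref{cartan}) and Proposition \ref{bound}, the integral of $|f_{\psi^{nY}}|$ over $K_HmK_H$ is at most
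$$C\sum_{Y'\in WY}e^{-\epsilon|\nu(m)-nY'|},$$
with $C$ independent of $n$. So the points at distance more than $r$ from all the $nY'$ give a contribution which tends to zero as $r\to\infty$, uniformly in $n$.

Fix $r$ and let $n$ be large. The balls of radius $r$ around the points $nY'$ are disjoint, and only those with $Y'\in\fa^{H,+}$ meet $\fa^{H,+}$. Take such a $Y'=x^{-1}Yx$, and conjugate by $x$ to work in $H_x$. The double cosets in its ball are those of the elements $y^nm$, where $m$ runs through the finitely many classes in the minimal Levi subgroup of $M_x$ which are dominant for $M_x$ and satisfy $|\nu(m)|\leq r$. Let $\Omega_r\subset M_x$ be the union of the corresponding Cartan double cosets. By Lemma \ref{volume}, the ball contributes
$$c\bar c\int_{\Omega_r}\iint f_{\psi^{nY}}(x^{-1}k_2^{-1}y^nm\,k_1x)\,\delta_{Q_x}(y^nm)^{-1}\,dk_1\,dk_2\,dm,$$
where $k_1,k_2$ run through $xK_Hx^{-1}$ with its probability measure. By Proposition \ref{limit}, this equals
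$$\xi_x(y)^n\Big(c\bar c\int_{\Omega_r}\iint f^M_{\psi[k_1x,k_2x]}(m)\,\xi_x(m)\,dk_1\,dk_2\,dm+o(1)\Big).$$
It tends to zero unless $x$ is critical. If $x$ is critical, the main term tends to $D_x(\psi)$ as $r\to\infty$.
\end{proof}

We can now define the Plancherel densities. Let $S$ be a subtorus of $A_L$ and $M$ its centralizer in $G$. Choose $Q=Q_Y$, for some $Y\in X_*(S)$ with centralizer $M$. We denote by $\cX(S,Q)$ the finite set of double cosets $MxH$ such that $S_x=S$ and $\xi_x|_S=1$. It is empty for all but finitely many $S$. For $x\in\cX(S,Q)$, let $b_{x,\chi}$ be the form on $\sigma_\chi\otimes\sigma_\chi^\vee$ attached by Proposition \ref{abel} to $(M,M_x,\xi_x)$. For $\chi$ outside a thin subset of $\cO^S$, we define a linear form on $\pi_\chi\otimes\pi_\chi^\vee$ by
$$\cP_{S,\chi}(u\otimes v)=\mu^M(\chi)\sum_{x\in\cX(S,Q)}\int_{Q_x\backslash H_x}\int_{\bar Q_x\backslash H_x}b_{x,\chi}\big(u(h_1x)\otimes(J_{Q|\bar Q}^{-1}v)(h_2x)\big)\,dh_2\,dh_1 .$$
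It is invariant under $H\times H$.

\begin{thm}\label{main}
Let $(G,H)$ be a tempered pair. For every amplitude $\psi$, the functions $\cP_{S,\chi}(\psi(\chi))$ are integrable on $\cO^S$, and
\begin{equation}\label{dec}
D_\psi=\sum_{S\subset A_L}\cP_{S,\chi}(\psi(\chi))\,d_S\chi .
\end{equation}
For almost all $\chi\in\cO^S$, the form $\cP_{S,\chi}$ does not depend on $Q$, and $\cP_{S,\chi}(u\otimes\bar u)\geq0$ for all $u$. For every $f\in C_c^\infty(G)$,
\begin{equation}\label{planch}
\int_Hf(h)\,dh=\sum_{(L,\tau)}\ \sum_{S\subset A_L}\ \int_{\cO^S}\cP_{S,\chi}\big(\pi_\chi(\check f)\big)\,d_S\chi ,
\end{equation}
with the pairs $(L,\tau)$ and the measures of (W3).
\end{thm}

If $f=f_1*f_2^*$, the left side of (\ref{planch}) is the scalar product in $L^2(H\backslash G)$ of the functions $g\mapsto\int_Hf_i(hg)\,dh$. So (\ref{planch}) is the Plancherel formula of $H\backslash G$.

\begin{proof}
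Step 1. Let $Y\in X_*(A_L)$ and $|\zeta|=1$. By dominated convergence, for regular $\varphi$,
$$\int_{\omega_\chi(y)=\zeta}\varphi\,dD_\psi=\lim_{N\to\infty}\frac1N\sum_{n=1}^N\zeta^n\int_Hf_{(\varphi\psi)^{nY}}(h)\,dh .$$
By Proposition \ref{infinity}, the integrals on the right have a limit. Hence $D_\psi$ vanishes on the set $\{\omega_\chi(y)=\zeta\}$ if $\zeta\neq1$, and
\begin{equation}\label{wiener}
\int_{\omega_\chi(y)=1}\varphi\,dD_\psi=\sum_{x\text{ critical}}D_x(\varphi\psi).
\end{equation}

Step 2. Let $\cZ$ be a coset, and let $S$ be the subtorus of $A_L$, of dimension the codimension of $\cZ$, such that $\omega_\chi|_S$ is constant on $\cZ$. We claim that, outside a thin subset of $\cZ$, the restrictions to $\cZ$ of the measures $D_\psi$ and $\cP_{S,\chi}(\psi(\chi))\,d_S\chi$ are equal.

Let $M$ and $Q$ be as in the definition of $\cP_{S,\chi}$. By avoiding finitely many proper subspaces, choose $Y\in X_*(S)$ such that $Q_Y=Q$, and such that $wY\in\fa^H$ only if $wSw^{-1}\subset A_0^H$. Then $S_x\supset S$ for every $x$ critical for $Y$, and the critical $x$ with $S_x=S$ are the elements of $\cX(S,Q)$.

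The function $\omega_\chi(y)$ is constant on $\cZ$. If its value is not $1$, both measures vanish on $\cZ$. Suppose that it is $1$.

For a critical $x$ with $S_x\neq S$, choose $Z\in X_*(S_x)$ outside $X_*(S)$, and put $p_x=1-\omega_\chi(Z(\varpi))$. Since $Z(\varpi)$ is central in $M$, lies in $M_x$ and is in the kernel of $\xi_x$, we have $D_x(p_x\varphi\psi)=0$ for all $\varphi$.

For $x\in\cX(S,Q)$, the number $D_x(\psi)$ involves finitely many amplitudes $\psi[h_1x,h_2x]$. Let $p_x$ be the product of the $S$-multipliers attached to them by Proposition \ref{abel}.

The product $p$ of all the $p_x$ is an $S$-multiplier. By (\ref{wiener}) and (\ref{abelint}), for all regular $\varphi$,
$$\int_{\omega_\chi(y)=1}p\,\varphi\,dD_\psi=\int_{\cO^S}p(\chi)\varphi(\chi)\,\cP_{S,\chi}(\psi(\chi))\,d_S\chi .$$
Regular functions are dense in $C(\cO)$, and the zeros of $p$ are thin in $\cZ$. This proves the claim.

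Step 3. Apply the claim to the components of $\cO^S$. A thin subset is negligible for $d_S\chi$, and $D_\psi$ is a finite measure which does not depend on $Q$ and is positive for $\psi=u\otimes\bar u$. This gives the integrability, the independence of $Q$ and the positivity.

Let $D'$ be the difference of the two sides of (\ref{dec}), and let $\cZ$ and $S$ be as in Step 2. For $S'\neq S$, either $\cO^{S'}\cap\cZ$ is thin in $\cZ$, or $\cZ$ lies in a component of $\cO^{S'}$ of larger dimension and is negligible for $d_{S'}\chi$. So, by Step 2, the restriction of $D'$ to $\cZ$ is carried by finitely many cosets of smaller dimension. By induction on the dimension, $D'$ vanishes on every coset, in particular on $\cO$. This proves (\ref{dec}), and (\ref{planch}) follows from (W3).
\end{proof}

\section{Square-integrable invariant forms on induced representations}

We now look at the atoms in (\ref{dec}). They come from $S=A_L$, for which $M=L$ and we can take $Q=P$. Put $\pi=I_P(\tau)$ and $\mu(\tau)=\mu^G(1)$. Suppose that $\tau$ is trivial on $A_L$. For $x\in\cX(A_L,P)$ and $v\in\tau^\vee$, we define an $H$-invariant form on $\pi$ by
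$$\ell_{x,v}(u)=\int_{P_x\backslash H_x}\int_{L_x/A_L}\langle\tau(l)u(hx),v\rangle\,\xi_x(l)\,dl\,dh .$$
The inner integral converges absolutely by Proposition \ref{abel}.

\begin{thm}\label{disc}
Let $(G,H)$ be a tempered pair. If $\mu(\tau)=0$, or if $\tau$ is not trivial on $A_L$, then $\pi$ has no nonzero square-integrable invariant form. Otherwise, the square-integrable invariant forms on $\pi$ have the same common kernel as the forms $\ell_{x,v}$. In particular, if $\Hom_H(\pi,\C)$ is finite dimensional, they are exactly the linear combinations of the $\ell_{x,v}$.
\end{thm}

By Lemma \ref{measure}, every irreducible subrepresentation of $L^2(H\backslash G)$ is a direct summand of some $I_P(\tau)$. So the theorem determines all of them.

\begin{proof}
Step 1. Let $u\in\pi$ and $\psi=u\otimes\bar u$. We show that $D_\psi(\{1\})=0$ if and only if all square-integrable forms vanish on $u$.

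Take $K'$ fixing $u$, and $e$ as in (\ref{coef}). Choose regular functions $\varphi_k$ with values in $[0,1]$ which decrease to the characteristic function of $\{1\}$. By (W3), the positive operators $R(\check f_{\varphi_k\psi})$ decrease to an operator $T$, and $D_\psi(\{1\})$ is a positive multiple of $\langle Te,e\rangle$. In the direct integral decomposition of $R$, the operator $T$ is zero outside the isotypic subspaces of the constituents of $\pi$. On $\pi$, the operators $\pi(\check f_{\varphi_k\psi})$ tend to a positive multiple of $\sum_wu_w\otimes\bar u_w$, where the $u_w$ are the images of $u$ under finitely many unitary automorphisms of $\pi$.

Hence $\langle Te,e\rangle=0$ if and only if $\iota(e)$ is orthogonal to all the $u_w$, for every continuous $G$-map $\iota$ from $L^2(H\backslash G)$ to the Hilbert completion of $\pi$. As $\iota$ can be composed with automorphisms of $\pi$, this says that $\langle\iota^*u,e\rangle=0$ for all $\iota$. The square-integrable forms are the forms $u'\mapsto(\iota^*u')(1)$, and $\langle\iota^*u,e\rangle$ is a nonzero multiple of $(\iota^*u)(1)$. Our assertion follows.

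Step 2. By Theorem \ref{main}, $D_\psi(\{1\})$ is zero if $\tau$ is not trivial on $A_L$, and it is a positive multiple of $\cP_{A_L,1}(u\otimes\bar u)$ otherwise. By (W1), this form is zero if $\mu(\tau)=0$.

Suppose that $\mu(\tau)\neq0$. By positivity, $\cP_{A_L,1}(u\otimes\bar u)=0$ if and only if $\cP_{A_L,1}(u\otimes v)=0$ for all $v\in\pi^\vee$. Since $J_{P|\bar P}^{-1}$ is bijective, this means that
\begin{equation}\label{kernel}
\sum_{x}\int_{P_x\backslash H_x}\int_{\bar P_x\backslash H_x}b_{x,1}\big(u(h_1x)\otimes u'(h_2x)\big)\,dh_2\,dh_1=0\quad\text{for all }u'\in I_{\bar P}(\tau^\vee).
\end{equation}
The term of index $x$ is $\ell_{x,v}(u)$, where $v$ is a multiple of the mean of $u'(xk)$ over $k\in K_H$. So (\ref{kernel}) holds if all the $\ell_{x,v}$ vanish on $u$.

Conversely, the orbits $\bar PxH$ are closed, because $\bar P_x\backslash H_x$ is compact. They are also distinct. Indeed, write $P=Q_Y$, and let $Y'\in WY\cap\fa^{H,+}$ correspond to $x$. Then $Q_{-Y'}$ is the only point of the orbit fixed by the minimal parabolic subgroup of $H$ opposite to the standard one, and $Q_{-Y'}$ determines $Y'$ in $WY$. We can therefore take $u'$ supported in a small neighbourhood of $\bar Px$, with a prescribed value $v$ at $x$. The left side of (\ref{kernel}) is then a positive multiple of $\ell_{x,v}(u)$. So (\ref{kernel}) implies that all the $\ell_{x,v}$ vanish on $u$.
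\end{proof}

\section{The case of Galois pairs}

Let $H=\mathbf H(F)$ and $G=\mathbf H(E)$, seen as a group over $F$, and let $\theta$ be the Galois involution of $G$. The Lie algebra of $G$ is the sum of two copies of that of $H$. Hence $\rho_G=2\rho_H$ on cocharacters of $H$, the pair is tempered, and all the characters $\xi_x$ are trivial.

Moreover $WY\cap\fa^{H,+}$ has at most one point. Indeed, two of its points are conjugate cocharacters of $\mathbf H$ over $E$, and both are dominant for a Borel subgroup contained in the minimal parabolic subgroup of $\mathbf H$. So each $\cX(S,Q)$ has at most one element, and after conjugating $L$ we may take it to be $x=1$.

We use two known results. First, spaces of invariant forms on representations of finite length are finite dimensional for symmetric pairs \cite{D1}. Second, for a Galois pair $(L,L')$ and a square-integrable representation $\tau$ of $L$ trivial on $A_L\cap L'$, every $L'$-invariant form on $\tau$ is $u\mapsto\int_{L'/(A_L\cap L')}\langle\tau(l)u,v\rangle\,dl$ for some $v\in\tau^\vee$ (\cite{Z}, see also \cite{BP1}).

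\begin{proof}[Proof of Theorem A]
If no conjugate of $A_L$ lies in $H$, then $\cX(A_L,P)$ is empty. If $A_L\subset H$, it is reduced to $x=1$. If $\tau$ is not trivial on $A_L$, then $\Hom_{L\cap H}(\tau,\C)$ is zero. Otherwise the inner integrals in the definition of the $\ell_{1,v}$ give all the elements of this space. The theorem is now a special case of Theorem \ref{disc}.
\end{proof}

For example, let $H=GL(m,D)$ for a central division algebra $D$ over $F$. On a general linear group over a division algebra, $\mu(\tau_1\otimes\dots\otimes\tau_k)$ vanishes exactly when two of the $\tau_i$ are isomorphic, and tempered induction is irreducible. So the discrete series of $GL(m,D)\backslash GL(m,D\otimes E)$ are the products $\tau_1\times\dots\times\tau_k$ of pairwise non isomorphic distinguished square-integrable representations of groups $GL(m_i,D\otimes E)$. For $D=F$ this agrees with \cite{BP2}.

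It remains to compute the regularized periods. Let $S$ be such that $\cX(S,Q)=\{1\}$, and put $M_z=M\cap H_z$ and $L_z=L\cap H_z$ for $z\in M$. Let $\theta_z$ be the conjugate of $\theta$ which fixes $H_z$. Write $\sigma_\chi=I_{P'}(\tau\chi)$, for a parabolic subgroup $P'$ of $M$ with Levi subgroup $L$.

We call a double coset $P'zM_1$ \emph{split} if its representative can be chosen so that $\theta_z$ preserves $A_L$, and $S$ is the identity component of $A_L\cap H_z$. Then $\theta_z(P')$ is opposite to $P'$, the double coset is open, and $P'\cap H_z=L_z$. We normalize the measure on $L_z$ so that integration over $L_z\backslash M_z$ is the restriction of integration over $P'\backslash M$. Let $\Omega$ be the union of the split double cosets. For $\ell\in\Hom_{L_z}(\tau\chi,\C)$ and $u\in\sigma_\chi$ supported in $\Omega$, we put
$$\Lambda(z,\ell)(u)=\int_{L_z\backslash M_z}\ell(u(hz))\,dh .$$

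\begin{prop}\label{open}
For $\chi$ outside a thin subset of $\cO^S$, each $\Lambda(z,\ell)$ extends uniquely to an $M_1$-invariant form on $\sigma_\chi$, and similarly for $\sigma_\chi^\vee$. If we write
$$\int_{L_z/S}\langle\tau\chi(l)u,v\rangle\,dl=\sum_i\ell_{z,i}(u)\,\ell'_{z,i}(v),$$
with bases $(\ell_{z,i})$ and $(\ell'_{z,i})$ of the invariant forms on $\tau\chi$ and on its contragredient, then
$$b_{1,\chi}=\sum_{z\text{ split}}\ \sum_i\Lambda(z,\ell_{z,i})\otimes\Lambda(z,\ell'_{z,i}).$$
If moreover $\mu^G(\chi)\neq0$, the rank of $\cP_{S,\chi}$ is $\sum_{z\text{ split}}\dim\Hom_{L_z}(\tau\chi,\C)$.
\end{prop}

\begin{proof}
Each of the finitely many double cosets has a representative $z$ such that $\theta_z$ preserves a maximal split torus of $L$ \cite{HW}. An invariant form on the sections over this double coset comes from a form on a Jacquet module of $\tau\chi$, which is equivariant under the fixed points of $\theta_z$ in $L\cap\theta_z(L)$ for a character independent of $\chi$ \cite{O}. For $a\in A_L$, the element $a\theta_z(a)$ is such a fixed point, and it is central in $L\cap\theta_z(L)$. So a nonzero form exists only if $\chi(a\theta_z(a))$ lies in a finite set.

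This confines $\chi$ to a thin subset of $\cO^S$, unless the projection of $Z+\theta_zZ$ to $\fa_L$ lies in $X_*(S)\otimes\mathbb R$ for all $Z\in\fa_L$. In the latter case, take a Euclidean structure invariant under the Weyl group and $\theta_z$. For $Z\in\fa_L$ orthogonal to $X_*(S)$ we get $\langle Z,Z+\theta_zZ\rangle=0$, hence $\theta_zZ=-Z$, and the double coset is split. Thus, outside a thin set, an invariant form on $\sigma_\chi$ or $\sigma_\chi^\vee$ is determined by its values on sections supported in $\Omega$.

If $u$ and $v$ are supported in $\Omega$, we compute $\langle\sigma_\chi(h)u,v\rangle$ as an integral over the open orbits, and obtain
$$\int_{M_1/S}\langle\sigma_\chi(h)u,v\rangle\,dh=\sum_z\int_{L_z\backslash M_z}\int_{L_z\backslash M_z}\int_{L_z/S}\langle\tau\chi(l)u(h_1z),v(h_2z)\rangle\,dl\,dh_1\,dh_2 .$$
The supports in $h_1$ and $h_2$ are compact, and the inner integral converges absolutely by Proposition \ref{abel} for the Galois pair $(L,L_z)$. So both sides converge absolutely, and they are equal to $b_{1,\chi}(u\otimes v)$. As $v$ varies, the invariant forms $b_{1,\chi}(\,\cdot\otimes v)$ provide extensions of all the $\Lambda(z,\ell)$, and likewise in the other variable. The formula for $b_{1,\chi}$ follows by uniqueness.

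Finally, if $\mu^G(\chi)\neq0$, then $\mu^M(\chi)\neq0$ and $J_{Q|\bar Q}^{-1}$ is bijective. Integration over a closed orbit is injective on invariant forms, so $\cP_{S,\chi}$ has the same rank as $b_{1,\chi}$.
\end{proof}

For $H=GL(2n,F)$, $\tau=\Delta^\sigma\otimes\Delta^\vee$ with $\Delta$ square-integrable, and $S$ the center of $H$, there is one split double coset. The forms $\Lambda$ are those of \cite{M1} on the representations $\Delta^\sigma|\ |^s\times\Delta^\vee|\ |^{-s}$. Theorem \ref{main} then says that, along this family, the Plancherel density of $H\backslash G$ is that of $G$ multiplied by the product of two such open orbit integrals.

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{volume}]
Put $K_N=K_H\cap N$ and $K_{\bar N}=K_H\cap\bar N$. We have $K_H\cap Q=K_NK_M$ and $K_H\cap\bar Q=K_MK_{\bar N}$. Integrating the characteristic function of $K_H$ gives
$$c=\frac{\vol(K_H)}{\vol(K_M)\vol(K_N)},\qquad \bar c=\frac{\vol(K_H)}{\vol(K_M)\vol(K_{\bar N})}.$$
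Let $d=\dim\bar N$. In the $d$-th exterior power of the Lie algebra of $H$, the line defined by $\bar N$ has stabilizer $\bar Q$, and $m$ expands it much more than the other weight spaces. Hence any $k\in K_H\cap mK_Hm^{-1}$ moves this line very little, and we can write $k=nk_M\bar n$ with $n\in K_N$, $k_M\in K_M$ and $\bar n\in K_{\bar N}$.

For $m$ as in the statement, $m^{-1}K_{\bar N}m$ and $mK_Nm^{-1}$ are contained in $K_H$. So $m^{-1}nk_Mm$ lies in $K_H\cap Q$, and we deduce that
$$K_H\cap mK_Hm^{-1}=(mK_Nm^{-1})\,(K_M\cap mK_Mm^{-1})\,K_{\bar N}.$$
The volume of this group is $\delta_Q(m)\vol(K_N)\vol(K_M\cap mK_Mm^{-1})\vol(K_{\bar N})$. The lemma follows from the identity $\vol(K_HmK_H)=\vol(K_H)^2/\vol(K_H\cap mK_Hm^{-1})$ and from the same identity in $M$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{error}]
We may take $\psi=u\otimes v$ constant, with $u$ and $v$ fixed by a group $K'$ as in (W4). Modulo $A_G$ and a compact set, every element of $M_0^+$ is a product of powers of finitely many dominant elements $a_i\in A_0$ with $\nu(a_i)_G=0$. On $\cO$, the operators $T_{a_i}(\chi)$ have spectral radius at most one. So for each $\eta>0$ there is a neighbourhood of $\cO$ on which
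$$\|T_m(\chi)\|\leq Ce^{\eta|\nu(m)^G|+\langle\mathrm{Re}\,\chi,\nu(m)_G\rangle}\qquad(m\in M_0^+).$$
Fix $a\in A_M$ strictly contracting $N$, with $\nu(a)_G=0$. By (W4), for $\chi$ near $\cO$, the eigenvalues of $T_a(\chi)$ near the unit circle are separated from the others. The spectral projector $\Pi(\chi)$ on the former is therefore holomorphic, it commutes with the $T_m(\chi)$, and $\|T_a(\chi)^n(1-\Pi(\chi))\|\leq Ce^{-\epsilon n}$.

For $\chi\in\cO$, Casselman's canonical lifting identifies the image of $\Pi(\chi)$ with the fixed vectors in the part of the normalized Jacquet module on which $A_M$ has unitary exponents. This part defines $\Phi_Q$. Hence
$$R(\chi,m)=q^{-\rho_G(\nu(m))}\langle T_m(\chi)(1-\Pi(\chi))u,v\rangle,$$
which is holomorphic near $\cO$. Under the hypothesis of the lemma we can write $m=a^nm'$, with $m'\in M_0^+$, with $|\nu(m')^G|\leq C|Z^G|$, and with $n\geq c'|Z^G|-1$ for some $c'>0$. The estimate follows by taking $\eta$ small compared with $c'\epsilon$.
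\end{proof}

\end{document}
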